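\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.9cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\sumstar}{\sideset{}{^\star}\sum}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Fourth moment of $GL(3)$ exponential sums]{Fourth moment bound for $GL(3)$ exponential sums: Shifted convolutions and the $L^1$ norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda(n)$ be the Hecke eigenvalues of a Hecke--Maass cusp form for $SL(3,\mathbb Z)$. We prove that the fourth moment of $\sum_{n\le X}\lambda(n)e(n\alpha)$ is $O(X^{17/7+\eps})$ and that its $L^1$ norm is $\gg X^{3/8-\eps}$. It follows that the $GL(3)\times GL(3)$ shifted convolution sum is $O(X^{5/7+\eps})$ for almost all shifts. The same exponent holds for the error term in the smoothed ternary additive divisor problem.
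\end{abstract}

\maketitle

\section{Introduction}

This paper is about the distribution of the values of the exponential sum
\[
\mathcal S(\alpha)=\sum_{n\le X}\lambda(n)e(n\alpha),\qquad e(z)=e^{2\pi iz},
\]
where $\lambda(n)$ are the normalized Hecke eigenvalues of a cusp form on $GL(3)$. The second moment of $\mathcal S$ has order $X$ by Rankin--Selberg theory. The fourth moment is the mean square of the shifted convolution sums
\[
C(h)=\sum_{1\le n,\,n+h\le X}\lambda(n+h)\overline{\lambda(n)}.
\]
Miller's pointwise estimate $\mathcal S(\alpha)\ll X^{3/4+\eps}$ \cite{Mi} shows that the fourth moment is $O(X^{5/2+\eps})$ and that the first moment is $\gg X^{1/4-\eps}$. To our knowledge nothing better has been proved. We improve both exponents.

\begin{theorem}\label{thm1}
Let $\lambda(n)$ be the normalized Hecke eigenvalues of a fixed Hecke--Maass cusp form for $SL(3,\mathbb Z)$. Then
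\[
\sum_{h\in\mathbb Z}|C(h)|^2=\int_0^1|\mathcal S(\alpha)|^4\dd\alpha\ll X^{17/7+\eps}.
\]
\end{theorem}

\begin{theorem}\label{thm2}
With the same notation,
\[
\int_0^1|\mathcal S(\alpha)|\dd\alpha\gg X^{3/8-\eps}.
\]
\end{theorem}

By Theorem \ref{thm1} we have
\[
|C(h)|\le X^{5/7+\eps}
\]
for all but $O(X^{1-\eps})$ shifts $h$. Cauchy's inequality extends this to the convolution of two different forms. To deduce the two theorems from a pointwise bound $\mathcal S(\alpha)\ll X^{\vartheta+\eps}$ and the second moment, one would need $\vartheta=5/7$ and $\vartheta=5/8$ respectively. The expected exponents in the theorems are $2$ and $1/2$, and we do not reach them.

The proof of Theorem \ref{thm1} also applies to the ternary divisor function $d_3$. Let $c_q(h)$ be the Ramanujan sum and put
\[
f_q(x)=\mathop{\mathrm{Res}}_{s=1}\ x^{s-1}\sum_{n\ge1}\frac{d_3(n)e(n/q)}{n^{s}}.
\]

\begin{theorem}\label{thm3}
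Fix a smooth real function $W$ supported in $[1,2]$, and write $W_h(x)=W(x/X)W((x+h)/X)$. Then
\[
\sum_{h\ne0}\Big|\sum_{n}d_3(n)d_3(n+h)W_h(n)-\sum_{q\ge1}c_q(h)\int f_q(x)f_q(x+h)W_h(x)\dd x\Big|^2\ll X^{17/7+\eps}.
\]
\end{theorem}

The main term here is the one predicted by Conrey and Gonek \cite{CG} in their work on the sixth moment of the zeta function. Background on $GL(3)$ forms can be found in \cite{Go}. From that theory we use the Voronoi formula and standard bounds for the coefficients.

For an individual shift, as far as we know, no power saving is available in the $GL(3)\times GL(3)$ problem. Earlier work on averages has mostly aimed at short ranges $|h|\le H$. For $d_3$, Baier, Browning, Marasingha and Zhao \cite{BBMZ} obtained a small power saving in mean square when $H\ge X^{1/3+\eps}$. Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT} reached $H\ge X^{8/33+\eps}$ with a saving of any power of $\log X$. For cusp forms, averages over $h$ without absolute values were studied by Harun and Singh \cite{HS} and by Dasgupta, Leung and Young \cite{DLY}. Our concern is the complementary question of how much can be saved for a typical shift. Lower bounds for $L^1$ norms with multiplicative coefficients have been studied by Pandey and Radziwi\l\l\ \cite{PR}, who obtained the exponent $1/4$ for the M\"obius and Liouville functions.

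Much more is known in lower rank. For a $GL(2)$ cusp form the bound $O(X^{1/2+\eps})$ of Wilton \cite{Wi} determines every moment up to a factor $X^\eps$. For $GL(3)\times GL(2)$ convolutions, Pitt \cite{Pi} (for $d_3$) and Munshi \cite{Mu1} (for cusp forms) proved power savings for a fixed shift. Two of our devices come from Munshi's work \cite{Mu1,Mu2}. The first is to use moduli that share a common factor. The second is to treat the $GL(3)$ coefficients as an arbitrary sequence once the Voronoi formula has been applied. The new ingredient is Proposition \ref{prop}, a fourth moment analogue of the large sieve for Kloosterman sums to such moduli. Its proof is elementary.

\section{The Set-up}

Let $A(m,n)$ be the Fourier coefficients of the form, with $A(1,1)=1$ and $\lambda(n)=A(1,n)$. They are multiplicative. Rankin--Selberg theory \cite{Go}, the Kim--Sarnak bound \cite{KS} and the Hecke relations give
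\begin{equation}\label{RS}
\sum_{n\le x}|A(n,1)|^2\sim cx\quad(c>0),\qquad A(m,n)\ll(mn)^{5/14+\eps}.
\end{equation}
Separating from $n$ the part composed of primes dividing $d$, we deduce that
\begin{equation}\label{norm}
\sum_{n\le x}\frac{|A(n,d)|^2}{n}\ll d\,x^{\eps}\qquad(x\ge1).
\end{equation}
Implied constants may depend on the form, on the weight $W$ and on $\eps$, and $\eps$ may change from line to line. A star on a sum restricts it to reduced residues, and
\[
S(a,m;q)=\sumstar_{x\bmod q}e\Big(\frac{a\bar x+mx}{q}\Big).
\]

\subsection{Smooth weights}\label{smooth}
Fix a nonzero smooth real function $W$ supported in $[1,2]$, and put
\[
F(\alpha)=F_N(\alpha)=\sum_n\lambda(n)W(n/N)e(n\alpha).
\]
For Theorems \ref{thm1} and \ref{thm2} we choose $W$ so that $\sum_NW(x/N)=1$ for $x>0$, where $N$ runs over the integral powers of $\sqrt2$. Then $\mathcal S$ is the convolution of $\sum_{N\le X}F_N$ with $\sum_{n\le X}e(n\alpha)$, which has $L^1$ norm $O(\log X)$. In the other direction, $F_{X/2}$ is the convolution of $\mathcal S$ with $\sum_nW(2n/X)e(n\alpha)$, which has bounded $L^1$ norm. So it suffices to prove, for large $N$, that
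\begin{equation}\label{goal}
\int_0^1|F|^4\ll N^{17/7+\eps},\qquad \int_0^1|F|\gg N^{3/8-\eps}.
\end{equation}
For Theorem \ref{thm3} we take $N=X$ and replace $\lambda$ by $d_3$ in the definition of $F$. We call this the divisor case.

Throughout, $K=N^\eta$, where $\eta>0$ is small in terms of $\eps$. Bounded powers of $K$ are absorbed into $N^\eps$.

\subsection{Dissection of the circle}
Put
\[
P=N^{1/7},\qquad R=N^{3/7},\qquad\text{so that}\quad PR^2=N.
\]
Let $\mathfrak M\subset\mathbb R/\mathbb Z$ be the union of the arcs $|\alpha-a/q|\le R/(qN)$ with $q\le R$ and $(a,q)=1$. These arcs are disjoint. Let $\mathfrak m$ be the complement of $\mathfrak M$. We cover $\mathfrak m$ by short arcs whose denominators have a prescribed prime factor.

\begin{lemma}\label{cover}
Let $N$ be large and $\alpha\in\mathfrak m$. For at least half of the primes $p\in(P,2P]$ there are integers $a,r$ such that
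\[
\frac R{4K}\le r\le6KR,\qquad p\nmid r,\qquad(a,pr)=1,\qquad\Big|\alpha-\frac a{pr}\Big|\le\frac{24K^2}{N}.
\]
\end{lemma}

\begin{proof}
Give $\mathbb R^2$ the norm $\|(r,a)\|=\max(|r|/R,\ R|pr\alpha-a|)$. Its unit ball has area $4$. Call $p$ bad if some nonzero $(r,a)\in\mathbb Z^2$ has norm at most $1/K$. In that case $r\ne0$, and we may take $r>0$. Write $(pr,a)=g\,(q_0,a_0)$ with $g\ge1$ and $(q_0,a_0)$ primitive. If $p\mid g$, then $q_0\le R$ and $|q_0\alpha-a_0|\le1/(PR)=R/N$, which puts $\alpha$ in $\mathfrak M$. Hence $p\mid q_0$.

The vector $(q_0,a_0)$ lies in the parallelogram
\[
|x|\le 2PR/K,\qquad|x\alpha-y|\le1/(KR),
\]
which does not depend on $p$ and has area $8P/K^2$. A symmetric convex set of area $V$ contains $O(1+V)$ primitive vectors, because its lattice points are either collinear or $O(V)$ in number. Also $0<q_0\le2P^4$, so $q_0$ has at most four prime factors greater than $P$. The number of bad primes is therefore $O(1+P/K^2)=o(P/\log P)$.

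Suppose that $p$ is not bad. By Minkowski's second theorem $\mathbb Z^2$ has a basis $v_1=(r_1,a_1)$, $v_2=(r_2,a_2)$ with both norms at most $2K$. We may assume $r_1\ge r_2\ge0$. Then
\[
1=|r_1(pr_2\alpha-a_2)-r_2(pr_1\alpha-a_1)|\le4Kr_1/R.
\]
The three vectors $(r,a)=v_1+jv_2$, $j=0,1,2$, are primitive and satisfy $R/(4K)\le r\le6KR$ and $|pr\alpha-a|\le6K/R$. No two of them are proportional modulo $p$. So at most one has $p\mid r$ and at most one has $p\mid a$. A remaining vector has all the required properties.
\end{proof}

\subsection{Outline of the argument}
This subsection is only a guide, and nothing in it is used later. By Lemma \ref{cover} we have to bound the fourth moment of $F(a/q)$ over the roughly $N$ fractions with $q=pr$, where $p\asymp P$ is fixed and $r\asymp R$. The Voronoi formula gives
\[
F(a/q)\approx\Big(\frac Nq\Big)^{1/2}\sum_{m\le M}b_mS(\bar a,m;q),\qquad M=\frac{q^3}N\asymp P^2R,\qquad\sum|b_m|^2\approx1 .
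\]
As a function of $\bar a$, the sum over $m$ is the Fourier transform of $x\mapsto\hat b(\bar x/q)$, where $\hat b(\xi)=\sum b_me(m\xi)$. For a single $q$ this transform could be concentrated at one point, and the fourth moment would then exceed its expected size by at least a factor $q=pr$. We give up the factor $r$ and recover the factor $p$.

To do so, we group the values of $\hat b$ into vectors $B_\theta=(\hat b((y+\theta)/p))_{y\bmod p}$. The modulus $pr$ involves the vectors with $\theta=u/r$. Modulo $p$, it translates $B_\theta$ by $-u\bar r$, inverts the variable and takes a Fourier transform. Now $B_\theta$ is essentially constant on intervals of length $p/M$. Each such interval contains many fractions $u/r$, and their classes $u\bar r$ are well spread modulo $p$. On average over the translation, the transform of any fixed vector has a fourth moment of the expected size.

Thus we lose only a factor $R$ against the expected bound $N^2$. There is also a term $NM^2$, which is what a single large value could contribute. The total is
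\[
N^2R+NM^2=N^2(R+P^3),
\]
and under the constraint $PR^2=N$ this is smallest for $P=N^{1/7}$. For the lower bound in Theorem \ref{thm2} there is no need to cover the circle. We can then take $p$ and $r$ both of size about $N^{1/4}$, and the loss drops to $N^{1/4}$.

\section{Voronoi Summation}

\subsection{The summation formula}
Let $\mu_1,\mu_2,\mu_3$ be the Langlands parameters of the form. They have sum zero and satisfy $|\Re\mu_j|<1/2$. Put $\gamma_\pm=\gamma_0\mp i\gamma_1$, where
\[
\gamma_\ell(s)=\frac{\pi^{-3s-3/2}}2\prod_{j=1}^3\frac{\Gamma\big(\frac{1+s+\mu_j+\ell}2\big)}{\Gamma\big(\frac{-s-\mu_j+\ell}2\big)}.
\]
For $g\in C_c^\infty(0,\infty)$ with Mellin transform $\tilde g$, and any $\sigma\ge-1/2$, let
\begin{equation}\label{G}
G_\pm(y)=\frac1{2\pi i}\int_{(\sigma)}y^{-s}\gamma_\pm(s)\tilde g(-s)\dd s.
\end{equation}

\begin{lemma}\label{voronoi}
For $(a,q)=1$ we have
\[
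\sum_n\lambda(n)e\Big(\frac{an}q\Big)g(n)=q\sum_\pm\sum_{d\mid q}\sum_{n\ge1}\frac{A(n,d)}{dn}\,S(\pm\bar a,n;q/d)\,G_\pm\Big(\frac{d^2n}{q^3}\Big).
\]
The same formula holds for $d_3$, with $\mu_j=0$, with coefficients $A(n,d)\ll(nd)^\eps$ that do not depend on $a$ or $q$, and with the additional term $\int g(x)f_q(x)\dd x$ on the right. Here $f_q$ is a real polynomial in $\log x$, of degree at most $2$, with coefficients $O(q^{-1+\eps})$.
\end{lemma}

\begin{proof}
The first statement is due to Miller and Schmid \cite{MS}; see also \cite{GL}. For the second see \cite{Li2}, and also \cite{Iv}.
\end{proof}

We take $g(x)=W(x/N)e(\beta x)$ and write $U=1+N|\beta|$. Let $E(a/q,\beta)$ denote the resulting sum over $\pm,d,n$, including the factor $q$. Then
\begin{equation}\label{FE}
F(a/q+\beta)=I_q(\beta)+E(a/q,\beta).
\end{equation}
Here $I_q=0$ in the cuspidal case. In the divisor case, for every $j\ge0$ and $q\le N$,
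\begin{equation}\label{Iq}
I_q(\beta)=\int W(x/N)f_q(x)e(\beta x)\dd x\ll_j N^{1+\eps}q^{-1}U^{-j}.
\end{equation}
The bound \eqref{norm} holds in both cases.

Stirling's formula and integration by parts give, for fixed $\sigma\ge-1/2$,
\begin{equation}\label{stirling}
\gamma_\pm(\sigma+it)\ll(1+|t|)^{3\sigma+3/2},\qquad\tilde g(-\sigma-it)\ll_jN^{-\sigma}(1+|t|/U)^{-j}.
\end{equation}
Hence
\begin{equation}\label{Gcrude}
G_\pm(y)\ll(yN)^{-\sigma}U^{3\sigma+5/2}.
\end{equation}
Suppose $q,U\le N$. Taking $\sigma$ large, we may restrict $E(a/q,\beta)$ to any range of $d,n$ that contains
\begin{equation}\label{trunc}
d^2n\le L:=K(qU)^3/N,
\end{equation}
with an error $O(N^{-10})$.

\subsection{Major arcs}
The next bound is the one behind Miller's theorem \cite{Mi}. We include the short proof.

\begin{lemma}\label{major}
For $q,U\le N$ we have $E(a/q,\beta)\ll N^\eps(qU)^{3/2}$. In particular $E(a/q,\beta)\ll N^\eps R^{3/2}$ on the arcs that make up $\mathfrak M$.
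\end{lemma}

\begin{proof}
For $yN\ge1$, the asymptotic expansion of the Voronoi kernel (\cite[Lemma 6.1]{Li1}, and \cite{Iv} for $\mu_j=0$) gives constants $c_\pm,c'_\pm$ such that
\[
G_\pm(y)=y\int g(x)\,\frac{c_\pm e(3(xy)^{1/3})+c'_\pm e(-3(xy)^{1/3})}{(xy)^{1/3}}\dd x+O\big((yN)^{1/3}\big),
\]
uniformly in $\beta$. The phases $\beta x\pm3(xy)^{1/3}$ have second derivatives of size $(yN)^{1/3}N^{-2}$. The second derivative test therefore gives $G_\pm(y)\ll(yN)^{1/2}$. For $yN<1$ we have $G_\pm(y)\ll U(yN)^{1/2}$ by \eqref{Gcrude}. Weil's bound now yields
\[
E(a/q,\beta)\ll N^{1/2+\eps}\sum_{d\mid q}\frac1{\sqrt d}\Big(\sum_{d^2n\le L}+\ U\sum_{d^2n\le q^3/N}\Big)\frac{|A(n,d)|}{\sqrt n}+N^{-10}.
\]
By Cauchy's inequality and \eqref{norm} this is $\ll N^\eps((qU)^{3/2}+Uq^{3/2})$. On $\mathfrak M$ we have $qU\le2R$.
\end{proof}

\subsection{Minor arcs}
On $\mathfrak m$ we use the following estimate, which is proved in Sections \ref{sec-cauchy}--\ref{sec-exc}. For a finite sequence, $\|\cdot\|$ denotes the $\ell^2$ norm.

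\begin{proposition}\label{prop}
Let $p$ be an odd prime, $Y\ge1/2$ and $M\ge1$. For any complex numbers $b_m$,
\[
\sum_{\substack{Y<r\le2Y\\p\nmid r}}\ \sumstar_{a\bmod pr}\Big|\sum_{1\le m\le M}b_mS(a,m;pr)\Big|^4\ll(pYM)^\eps(pY)^2\big(M^2+p^2Y^2+pY^3\big)\|b\|^4 .
\]
\end{proposition}

We apply it to the quantity
\[
\mathcal A(p,Y)=\sum_{\substack{Y<r\le2Y\\p\nmid r}}\ \sumstar_{a\bmod pr}\ \sup_{|\beta|\le24K^2/N}\Big|E\Big(\frac a{pr},\beta\Big)\Big|^4 .
\]

\begin{lemma}\label{minor}
Let $p$ be an odd prime, $1\le Y\le6Kp^3$ and $2pY\le N$. Then
\[
\mathcal A(p,Y)\ll N^{2+\eps}\Big(\frac{(pY)^6}{N^2}+p^2Y^2+pY^3\Big).
\]
\end{lemma}

\begin{proof}
Let $q=pr$. Since $U\le25K^2$, the number $L$ in \eqref{trunc} is at most $M:=50^3K^7(pY)^3/N$. Put
\[
T_{d,t}(a,c)=\sum_{n\le M/d^2}\frac{A(n,d)}{n^{1/2+it}}\,S(a,n;c).
\]
The coefficients here do not depend on $r$, $a$ or $\beta$. By \eqref{norm}, the fourth power of their norm is $O(d^2N^\eps)$. We truncate $E$ at $d^2n\le M$ and insert \eqref{G} with $\sigma=-1/2$. By \eqref{stirling},
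\[
E(a/q,\beta)\ll\Big(\frac Nq\Big)^{1/2}\sum_\pm\sum_{d\mid q}\int_{\mathbb R}\frac{|T_{d,t}(\pm\bar a,q/d)|}{(1+|t|/K^2)^2}\dd t+N^{-10}.
\]
A class modulo $q/d$ has at most $d$ lifts modulo $q$. So H\"older's inequality gives
\[
\mathcal A(p,Y)\ll1+\frac{N^{2+\eps}}{(pY)^2}\sup_t\sum_{d\le2pY}\Sigma_{d,t},\qquad
\Sigma_{d,t}=d\sum_{\substack{Y<r\le2Y\\p\nmid r,\ d\mid pr}}\ \sumstar_{a\bmod pr/d}|T_{d,t}(a,pr/d)|^4 .
\]

If $p\nmid d$, then $d\mid r$. Proposition \ref{prop}, with $Y/d$ and $M/d^2$ in place of $Y$ and $M$, gives
\[
\Sigma_{d,t}\ll N^\eps d^{-1}(pY)^2(M^2+p^2Y^2+pY^3).
\]

If $d=pf$, then $f\mid r$ and the modulus is $c=r/f$. For a sequence $b$ supported on $[1,Z]$, orthogonality gives
\[
\sum_{a\bmod c}\Big|\sum_mb_mS(a,m;c)\Big|^2=c\sumstar_{x\bmod c}\Big|\sum_mb_me\Big(\frac{mx}c\Big)\Big|^2\le c(c+Z)\|b\|^2 .
\]
The fourth moment is at most the square of this. There are at most $2Y/f$ values of $r$, so
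\[
\Sigma_{d,t}\ll N^\eps(pf)^3\Big(\frac Yf\Big)^3\Big(\frac{Y^2}{f^2}+\frac{M^2}{(pf)^4}\Big)\ll N^\eps f^{-2}(pY)^2\Big(pY^3+\frac Y{p^3}M^2\Big).
\]
The lemma follows on summing over $d$ and using $Y\le6Kp^3$.
\end{proof}

\section{Cauchy and Parseval}\label{sec-cauchy}

We begin the proof of Proposition \ref{prop}. Normalize so that $\|b\|=1$, and put
\[
D=\lceil\max(M/p,\,2Y)\rceil,\qquad\hat b(\xi)=\sum_mb_me(m\xi).
\]
Then $b$ is supported on $[1,pD]$ and $pD\asymp M+pY$. It is enough to bound the left side of the proposition by
\begin{equation}\label{target}
O\big(D^\eps(p^4Y^2D^2+p^3Y^5)\big).
\end{equation}
In Sections \ref{sec-cauchy}--\ref{sec-exc}, $r$ always satisfies $Y<r\le2Y$ and $p\nmid r$, and $u$ satisfies $0\le u<r$ and $(u,r)=1$.

\subsection{Splitting the modulus}
Opening the Kloosterman sum gives
\[
T:=\sum_mb_mS(a,m;pr)=\sumstar_{x\bmod pr}e\Big(\frac{a\bar x}{pr}\Big)\hat b\Big(\frac x{pr}\Big).
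\]
Write $x=yr+vp$, where $y$ and $v$ are reduced residues modulo $p$ and $r$. Then write $vp=kr+u$ with $0\le u<r$. As $v$ varies, $u$ runs over the reduced residues modulo $r$, and
\[
k\equiv k(u,r):=-u\bar r\pmod p .
\]
We have $x\equiv yr\pmod p$, $x\equiv u\pmod r$ and $x/(pr)=(y+k+u/r)/p$. Put $a_1=a\bar r^2\bmod p$ and $a_2=a\bar p\bmod r$. Then
\begin{equation}\label{split}
T=\sum_ue\Big(\frac{a_2\bar u}r\Big)\sumstar_{y\bmod p}e\Big(\frac{a_1\bar y}p\Big)\,\hat b\Big(\frac{y+k(u,r)+u/r}p\Big).
\end{equation}
The pair $(a_1,a_2)$ determines $a$, and $a_1\ne0$. For a function $B$ on $\mathbb F_p$ and $k\in\mathbb F_p$, we define
\[
\mathcal F_kB(a)=\sumstar_{y\bmod p}e\Big(\frac{a\bar y}p\Big)B(y+k),\qquad\mathfrak C(k,B)=\sumstar_{a\bmod p}|\mathcal F_kB(a)|^4 .
\]

\subsection{Discretization}
Divide $[0,1)$ into the cells $[j/D,(j+1)/D)$, $0\le j<D$. Write $u/r=(j+\delta)/D$, where $j=j(u,r)$ is an integer and $0\le\delta=\delta(u,r)<1$. For $\nu\ge0$ and $y\in\mathbb F_p$ put
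\[
B^{(\nu)}_j(y)=\sum_mb_m\Big(\frac m{pD}\Big)^\nu e\Big(\frac{m(yD+j)}{pD}\Big).
\]
Expanding $e(m\delta/(pD))$ as a power series in \eqref{split}, we find
\[
T=\sum_{\nu\ge0}\frac{(2\pi i)^\nu}{\nu!}\sum_u\delta(u,r)^\nu\,e\Big(\frac{a_2\bar u}r\Big)\mathcal F_{k(u,r)}B^{(\nu)}_{j(u,r)}(a_1).
\]
By Minkowski's inequality it suffices to treat the inner sum for one $\nu$, with a bound uniform in $\nu$. We fix $\nu$ and write $B_j=B_j^{(\nu)}$. The vectors $B_j$ do not depend on $r$, and Parseval's identity modulo $pD$ gives
\[
\sum_{0\le j<D}\|B_j\|^2\le pD .
\]

We sort the indices $j$ dyadically by the size of $\|B_j\|$, putting all those with $\|B_j\|^2\le p$ in one class. There are $O(\log 2D)$ classes. For each class $\Theta$ there is a number $\Lambda$ such that
\begin{equation}\label{class}
\|B_j\|\le\Lambda\quad(j\in\Theta),\qquad|\Theta|\Lambda^2\le4pD .
\end{equation}
By Minkowski's inequality again, we may restrict to a single class. Put
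\[
\mathcal U_r=\{u:\ j(u,r)\in\Theta\},\qquad n_r=|\mathcal U_r| .
\]
Since $r\le D$, different values of $u$ give different cells. Hence $n_r\le|\Theta|$.

\subsection{Cauchy's inequality}
For any complex numbers $z_u$,
\begin{align*}
\sum_{a_2\bmod r}\Big|\sum_{u\in\mathcal U_r}z_ue\Big(\frac{a_2\bar u}r\Big)\Big|^4
&=r\sum_{s\bmod r}\Big|\sum_{\substack{u,u'\in\mathcal U_r\\\bar u+\bar u'\equiv s}}z_uz_{u'}\Big|^2\\
&\le rn_r\Big(\sum_{u\in\mathcal U_r}|z_u|^2\Big)^2\le rn_r^2\sum_{u\in\mathcal U_r}|z_u|^4 .
\end{align*}
We apply this for each $a_1\ne0$ and sum over $a_1$ and $r$. It remains to show that
\begin{equation}\label{Omega}
\Omega=Y\sum_rn_r^2\sum_{u\in\mathcal U_r}\mathfrak C\big(k(u,r),B_{j(u,r)}\big)
\end{equation}
satisfies the bound \eqref{target}.

Fix a nonnegative Schwartz function $\psi$ with $\psi\ge1$ on $[0,1]$ and with Fourier transform $\hat\psi$ supported in $[-1,1]$. We call $r$ \emph{typical} if
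\begin{equation}\label{typical}
n_r\le4\hat\psi(0)\,|\Theta|Y/D,
\end{equation}
and \emph{exceptional} otherwise. Accordingly we write $\Omega=\Omega_{\mathrm{typ}}+\Omega_{\mathrm{exc}}$.

\section{Character Sums}

The next lemma says that the sum of $\mathfrak C(k,B)$ over all $p$ values of $k$ obeys, up to a constant, the trivial bound for a single $k$. It is similar in spirit to the $L^4$ extension estimate for the parabola over $\mathbb F_p$ \cite{MT}, and to the fact that a complete set of mutually unbiased bases is a $2$-design \cite{KR}.

\begin{lemma}\label{char}
For every function $B$ on $\mathbb F_p$,
\[
\mathfrak C(k,B)\le p^2\|B\|^4\quad(k\in\mathbb F_p),\qquad\text{and}\qquad\sum_{k\bmod p}\mathfrak C(k,B)\ll p^2\|B\|^4 .
\]
\end{lemma}

\begin{proof}
The first bound follows from $\sum_a|\mathcal F_kB(a)|^2\le p\|B\|^2$.

For the second, let $c$ be the mean value of $B$, so that $p|c|^2\le\|B\|^2$. The transform of the constant function $c$ equals $-c$ at every $a\ne0$. Its contribution is at most $p^2|c|^4\le\|B\|^4$. We may therefore assume that $\sum_yB(y)=0$. Adding the term $a=0$ and using orthogonality, we get
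\begin{equation}\label{energy}
\mathfrak C(k,B)\le p\sum_{s\bmod p}\Big|\sum_{\substack{y_1,y_2\ne k\\\overline{(y_1-k)}+\overline{(y_2-k)}=s}}B(y_1)B(y_2)\Big|^2 .
\end{equation}
Clearing denominators turns the condition into
\[
y_1+y_2-2k=s(y_1-k)(y_2-k).
\]
This introduces exactly one new solution, namely $y_1=y_2=k$. In the coordinates $\xi=y_1+y_2$, $\zeta=y_1y_2$ the equation defines a line
\[
\ell_{k,s}:\quad(1+sk)\xi-s\zeta=2k+sk^2
\]
in $\mathbb F_p^2$. If $s=0$ this is the line $\xi=2k$, which determines $k$. If $s\ne0$ it is
\[
\zeta=(k+\bar s)\xi-(k+\bar s)^2+\bar s^2,
\]
which determines $k+\bar s$ and $\bar s^2$. So each line arises from at most two pairs $(k,s)$.

Put
\[
\Phi(\xi,\zeta)=\sum_{\substack{y_1+y_2=\xi\\y_1y_2=\zeta}}B(y_1)B(y_2).
\]
This sum has at most two terms, so $\sum|\Phi|^2\le2\|B\|^4$. Also $\sum\Phi=(\sum B)^2=0$. Every point of $\mathbb F_p^2$ lies on $p+1$ lines, and two distinct points lie on exactly one. Therefore
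\[
\sum_{\ell}\Big|\sum_{z\in\ell}\Phi(z)\Big|^2=p\sum_z|\Phi(z)|^2+\Big|\sum_z\Phi(z)\Big|^2\le2p\|B\|^4 .
\]
The inner sum in \eqref{energy} equals $\sum_{z\in\ell_{k,s}}\Phi(z)-B(k)^2$. Hence
\[
\sum_k\mathfrak C(k,B)\le2p\Big(4p\|B\|^4+p\sum_k|B(k)|^4\Big)\le10p^2\|B\|^4 .\qedhere
\]
\end{proof}

\section{Typical Moduli}

For typical $r$ we gain from the variation of $k(u,r)$ within a cell.

\begin{lemma}\label{lem-typ}
We have $\Omega_{\mathrm{typ}}\ll p^4Y^2D^2+p^3Y^5$.
\end{lemma}

\begin{proof}
Suppose that $(u,r)\ne(u',r')$ and $k(u,r)=k(u',r')$. Both fractions are reduced, so $ur'-u'r$ is a nonzero multiple of $p$. Thus
\[
\Big|\frac ur-\frac{u'}{r'}\Big|\ge\frac p{4Y^2}.
\]
It follows that, for given $j$ and $k$, at most $1+4Y^2/(pD)$ pairs $(u,r)$ have $j(u,r)=j$ and $k(u,r)=k$.

In \eqref{Omega} we bound $n_r$ by \eqref{typical}, and then extend the sum to all $r$ by positivity. The second part of Lemma \ref{char} gives
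\begin{align*}
\Omega_{\mathrm{typ}}&\ll Y\Big(\frac{|\Theta|Y}D\Big)^2\Big(1+\frac{Y^2}{pD}\Big)\sum_{j\in\Theta}\ \sum_{k\bmod p}\mathfrak C(k,B_j)\\
&\ll\frac{p^2Y^3}{D^2}\Big(1+\frac{Y^2}{pD}\Big)|\Theta|^3\Lambda^4 .
\end{align*}
By \eqref{class} and $|\Theta|\le D$ we have $|\Theta|^3\Lambda^4\ll p^2D^3$. So $\Omega_{\mathrm{typ}}\ll p^4Y^3D+p^3Y^5$. Since $Y\le D$, the lemma follows.
\end{proof}

\section{Exceptional Moduli}\label{sec-exc}

For exceptional $r$ the trivial bound on $\mathfrak C$ is enough, because such moduli are rare.

\begin{lemma}\label{lem-exc}
We have $\Omega_{\mathrm{exc}}\ll D^\eps p^4Y^2D^2$.
\end{lemma}

\begin{proof}
Consider the $1$-periodic function
\[
\omega(\theta)=\sum_{j\in\Theta}\sum_{l\in\mathbb Z}\psi(D\theta-j-lD).
\]
It is at least $1$ on the cells indexed by $\Theta$. The integers $j+lD$ are distinct, so $0\le\omega\ll1$. The Fourier coefficients $\hat\omega(n)$ vanish for $|n|>D$, and $\hat\omega(0)=\hat\psi(0)|\Theta|/D$. In particular
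\[
\sum_n|\hat\omega(n)|^2=\int_0^1\omega^2\ll\int_0^1\omega\ll\frac{|\Theta|}D .
\]
Now
\[
n_r\le\sum_{v\bmod r}\omega(v/r)=r\sum_l\hat\omega(rl)\le2\hat\psi(0)\frac{|\Theta|Y}D+2Y\sum_{0<|l|\le D/Y}|\hat\omega(rl)| .
\]
If $r$ is exceptional, the first term on the right is less than $n_r/2$. Cauchy's inequality and the divisor bound then give
\[
\sum_{r\ \mathrm{exceptional}}n_r^2\ll Y^2\cdot\frac DY\sum_r\sum_{l\ne0}|\hat\omega(rl)|^2\ll D^\eps Y|\Theta| .
\]
We combine this with the first part of Lemma \ref{char}, the bound $n_r\le|\Theta|$, and \eqref{class}. The result is
\[
\Omega_{\mathrm{exc}}\le Yp^2\Lambda^4\sum_{r\ \mathrm{exceptional}}n_r^3\ll D^\eps p^2Y^2|\Theta|^2\Lambda^4\ll D^\eps p^4Y^2D^2 .\qedhere
\]
\end{proof}

Lemmas \ref{lem-typ} and \ref{lem-exc} show that $\Omega$ satisfies \eqref{target}. This proves Proposition \ref{prop}, and with it Lemma \ref{minor}.

\section{Conclusion}

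\subsection{Proof of Theorem \ref{thm1}}
We first treat $\mathfrak m$, in the cuspidal and divisor cases together. Average the coverings of Lemma \ref{cover} over the primes $p\in(P,2P]$, and split the range of $r$ dyadically. For each $p$ the arcs have total length $O(N^\eps)$, and on them $I_{pr}(\beta)\ll N^\eps R$ by \eqref{Iq}. So \eqref{FE} gives
\[
\int_{\mathfrak m}|F|^4\ll N^\eps R^4+N^{-1+\eps}\max_{P<p\le2P}\ \max_{R/(8K)\le Y\le6KR}\mathcal A(p,Y).
\]
Lemma \ref{minor} applies because $R=P^3$. We have $(PR)^6/N^2=PR^3=N^{10/7}$ and $P^2R^2=N^{8/7}$. Therefore
\begin{equation}\label{minorbound}
\int_{\mathfrak m}|F|^4\ll N^{17/7+\eps}.
\end{equation}
In the cuspidal case, Lemma \ref{major} and \eqref{RS} give
\[
\int_{\mathfrak M}|F|^4\ll N^\eps R^3\int_0^1|F|^2\ll N^{16/7+\eps}.
\]
This proves the first bound in \eqref{goal}, and hence Theorem \ref{thm1}.

\subsection{Proof of Theorem \ref{thm2}}
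Put $P_1=N^{1/4}/K$. Let $\mathcal Q$ be the set of products $q=pr$ of primes $p\in(P_1,2P_1]$ and $r\in(2P_1,4P_1]$. Write
\[
\mathcal M_k=\sum_{q\in\mathcal Q}\ \sumstar_{a\bmod q}|F(a/q)|^k .
\]
Lemma \ref{minor} gives $\mathcal A(p,2P_1)\ll N^{3+\eps}$ for each $p$, so
\begin{equation}\label{M4}
\mathcal M_4\ll N^{13/4+\eps}.
\end{equation}
We also need a lower bound for the second moment.

\begin{lemma}\label{lower}
For large $N$ and every $q\in\mathcal Q$ we have $\sum^\star_{a\bmod q}|F(a/q)|^2\gg qN$.
\end{lemma}

\begin{proof}
Here $\beta=0$, so $G_\pm(y)=H_\pm(yN)$ with continuous functions $H_\pm$ independent of $N$. They are not both identically zero, since their sum has Mellin transform $2\gamma_0(s)\tilde W(-s)$. The length in \eqref{trunc} is $L=Kq^3/N\ll q/K^3$. Every divisor $d>1$ of $q$ has $d^2>P_1^2\ge q/8>L$, so only $d=1$ remains. Thus
\[
F(a/q)=V(\bar a)+O(N^{-10}),\qquad V(a)=\sum_{0<|m|\le L}z_mS(a,m;q),
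\]
where $z_{\pm n}=qA(n,1)n^{-1}H_\pm(nN/q^3)$ for $n\ge1$.

Let $Z=\sum_{(m,q)=1}|z_m|^2$. For a primitive character $\chi$ modulo $q$, with Gauss sum $\tau(\chi)$, we have
\[
\sum_a\chi(a)S(a,m;q)=\tau(\chi)^2\bar\chi(m).
\]
Parseval's identity on $(\mathbb Z/q\mathbb Z)^\times$ therefore gives
\[
\sumstar_{a\bmod q}|V(a)|^2\ge\frac{q^2}{\varphi(q)}\sum_{\chi\ \mathrm{primitive}}\Big|\sum_mz_m\bar\chi(m)\Big|^2 .
\]
Since $2L<q$, the corresponding sum over all $\chi$ equals $\varphi(q)Z$. The imprimitive characters are induced from the moduli $p$ and $r$, and by orthogonality they contribute $O((P_1+L)Z)=o(qZ)$. Hence $\sum^\star_a|V(a)|^2\gg q^2Z$.

One of $|H_\pm|$ is bounded away from zero on a fixed interval $[y_1,y_2]\subset(0,\infty)$. Put $x=q^3/N$. By \eqref{RS}, the sum of $|A(n,1)|^2$ over $y_1x\le n\le y_2x$ is $\gg x$. By \eqref{RS} and multiplicativity, the terms with $(n,q)>1$ contribute only $O(xP_1^{-2/7+\eps})$. So $Z\gg q^2/x=N/q$, which proves the lemma.
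\end{proof}

Summing over $q\in\mathcal Q$ gives $\mathcal M_2\gg N^{2-\eps}$. By H\"older's inequality and \eqref{M4},
\[
\mathcal M_1\ge\mathcal M_2^{3/2}\mathcal M_4^{-1/2}\gg N^{11/8-\eps}.
\]
The fractions $a/q$ in $\mathcal M_1$ are $1/N$-separated, because $q\le\sqrt N$. Also $F$ is a trigonometric polynomial of degree at most $2N$. It therefore equals its convolution with a de la Vall\'ee Poussin kernel, which is $O(N(1+N|\alpha|)^{-2})$ for $|\alpha|\le1/2$. It follows that $\mathcal M_1\ll N\int_0^1|F|$. This proves the second bound in \eqref{goal}, and hence Theorem \ref{thm2}.

\subsection{Proof of Theorem \ref{thm3}}
We are now in the divisor case. The sum $\sum_nd_3(n)d_3(n+h)W_h(n)$ is the $h$-th Fourier coefficient of $|F|^2$. We compare $|F|^2$ with the periodic function
\[
\Psi(\alpha)=\sum_{q\le R}\ \sum_{\substack{a\in\mathbb Z\\(a,q)=1}}|I_q(\alpha-a/q)|^2 .
\]
Its $h$-th Fourier coefficient is the main term of Theorem \ref{thm3}, truncated at $q\le R$. For $h\ne0$, the bound $|c_q(h)|\le(q,h)$ shows that the omitted terms total $O(N^{1+\eps}/R)$, and they vanish for $|h|>N$. Their contribution to the mean square is $O(N^{3+\eps}/R^2)=O(N^{15/7+\eps})$. By Parseval's identity it remains to prove that
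\begin{equation}\label{last}
\int_0^1\big(|F|^2-\Psi\big)^2\ll N^{17/7+\eps}.
\end{equation}

Write $\Psi=\Psi_0+\Psi_1$, where $\Psi_0$ collects the terms with $|\alpha-a/q|\le R/(qN)$. By \eqref{Iq}, each term of $\Psi_1$ is
\[
\ll N^{2+\eps}R^{-2}(1+N|\alpha-a/q|)^{-2}.
\]
The fractions $a/q$ are $1/N$-separated, so $\Psi_1\ll N^{8/7+\eps}$. This is admissible in \eqref{last}.

The function $\Psi_0$ vanishes on $\mathfrak m$, where we use \eqref{minorbound}. On the arc of $\mathfrak M$ around $a/q$ it equals $|I_q(\alpha-a/q)|^2$. So \eqref{FE}, Lemma \ref{major} and \eqref{Iq} give
\[
\int_{\mathfrak M}\big(|F|^2-\Psi_0\big)^2\ll N^\eps R^3\int_0^1\big(|F|^2+\Psi_0\big)\ll N^{1+\eps}R^3=N^{16/7+\eps}.
\]
This proves \eqref{last} and completes the proof of Theorem \ref{thm3}.

\end{document}
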